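\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\newtheorem{cor}[lem]{Corollary}
\newenvironment{pf}[1][Proof]{\noindent{\sc #1}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}

\title{Existence of non-trivial solutions of the $H$-system\\ on Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\sc abstract}. On a compact Riemann surface which is not simply connected, we find a solution of $\Delta u=2u_x\wedge u_y$, vanishing on the boundary if there is one, which is neither constant nor a branched covering of a sphere. The conformal structure is arbitrary, and the topological assumption is necessary. The problem is variational and lacks compactness. We compare the sublevels of the energy with spaces of weighted Dirac masses, using test functions made of spheres which roll along parallel closed curves.

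\bigskip
\centerline{\bf AMS subject classification: 35J50, 35J57, 53A10, 58E05}

\section{Introduction}

The solvability of a conformally invariant equation often depends on the topology of the underlying space. The classical instance is the Dirichlet problem for
\begin{equation}\label{eq:scalar}
-\Delta u=u^{\frac{n+2}{n-2}},\qquad u>0,
\end{equation}
in a bounded domain of $\R^n$. It has no solution if the domain is star-shaped. Coron \cite{co} found a solution when the domain has a small hole. Bahri and Coron \cite{bc} then removed the smallness assumption: it suffices that the reduced homology with $\Z_2$ coefficients be non-zero.

In dimension two the role of \eqref{eq:scalar} is played by the {\em $H$-system}. Given a compact connected Riemann surface $\Sigma$, with smooth and possibly empty boundary, one looks for maps $u:\Sigma\to\R^3$ such that
\begin{equation}\label{eq:H}
\Delta u=2\,u_x\wedge u_y\quad\hbox{in }\Sigma,\qquad\qquad u=0\quad\hbox{on }\partial\Sigma .
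\end{equation}
Here $x+iy$ is any local holomorphic coordinate. Conformal solutions parametrize branched surfaces of mean curvature one. With non-constant boundary data on the disc, this is the system through which Brezis and Coron \cite{brc1} and Struwe \cite{st} settled Rellich's conjecture.

We call a solution of \eqref{eq:H} {\em trivial} if its image lies in a sphere of radius one. When $\partial\Sigma\neq\emptyset$ the only trivial solution is $u=0$. When $\Sigma$ is closed, the trivial solutions are the constants and the branched coverings of unit spheres given by meromorphic functions, see Section \ref{s:pr}. There are no other solutions on the disc, by a theorem of Wente \cite{w2}, or on the sphere, by \cite[Lemma A.1]{brc2}.

In the same paper of 1975 Wente constructed non-trivial solutions on doubly connected domains, using their rotational symmetry. Takahashi \cite{ta} obtained $K$ solutions on certain planar domains with $K$ holes, under conditions on the conformal type. Ge \cite{ge} treated a related problem on domains with small holes. On closed surfaces, examples for particular conformal structures come from the immersions of Wente \cite{w3} and Kapouleas \cite{ka}. The interaction of bubbles for the $H$-system was studied by Chanillo and Malchiodi \cite{cm}. As far as we know, it has remained open whether topology alone produces a solution, as it does for \eqref{eq:scalar}. This includes the case of a general planar domain with two holes. We give a complete answer.

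\begin{thm}\label{th:ex}
Problem \eqref{eq:H} has a non-trivial solution if and only if $\Sigma$ is not simply connected.
\end{thm}

The proof also controls the energy. Recall that the modulus of the cylinder $(\R/L\Z)\times(0,h)$ is $h/L$.

\begin{thm}\label{th:en}
There is an absolute constant $C_0$ with the following property. If $\Sigma$ contains an annulus of modulus $\mathfrak m$ whose core curve is non-zero in $H_1(\Sigma;\Z)$, then \eqref{eq:H} has a non-trivial solution with
$$\int_\Sigma|\nabla u|^2\le C_0\Big(1+\frac1{\mathfrak m}\Big).$$
\end{thm}

\begin{rem}\rm
(a) In particular, \eqref{eq:H} has a non-zero solution on every smooth bounded planar domain with at least one hole, whatever the number, size and position of the holes.

(b) Every closed Riemann surface of positive genus carries a non-trivial solution. We do not claim that this solution is conformal: its Hopf differential is holomorphic, but need not vanish.

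(c) The bound in Theorem \ref{th:en} does not involve the genus or the number of boundary components. We prove no multiplicity result.
\end{rem}

We now describe the argument. Solutions are critical points of a quotient $E$, normalized so that a round sphere has energy one. We follow the scheme introduced by Djadli and Malchiodi \cite{dm} for the $Q$-curvature problem. One maps the {\em formal barycenters} $\sum t_i\delta_{z_i}$ into sublevels of the functional by superposing bubbles. In the opposite direction, one uses a map which depends on a function only through a probability measure, taken with the weak topology. The composition of the two maps is then shown to be topologically non-trivial. Three features of \eqref{eq:H} require changes to this scheme.

First, there are bubbles of every degree, and on a closed surface there are trivial solutions of arbitrarily high energy. An almost critical point at level $j$ therefore need not have $j$ distinct centers. However, if all solutions are trivial, its energy density is close to a measure which determines a divisor of degree $j$, up to linear equivalence when $\Sigma$ is closed. A non-zero class in $H^1(\Sigma;\Z)$ turns this divisor into a point of the circle. This gives the map in the opposite direction.

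Second, we have no good estimate for superpositions of colliding bubbles. We avoid collisions by placing each bubble on its own closed curve, the curves being parallel and disjoint. The resulting barycenters form the join of $j$ circles, which is a sphere $S^{2j-1}$. This introduces a factor $j$ in a boundary formula, which is harmless with real coefficients.

Third, positive bubbles for \eqref{eq:scalar} always attract, whereas here the interaction depends on a relative rotation and vanishes to leading order for parallel bubbles. We let the bubbles roll rapidly along the curves. Then, up to bounded terms, no pair repels and close pairs attract strongly. For a suitable number $k$ of bubbles the energy of the whole family falls below $k$.

The contradiction comes from a descending induction based on cap products, which is due to Bahri and Coron \cite{bc}. Joins of barycenters of disjoint curves were used for the Toda system in \cite{bjmr}. The two-bubble formula in Lemma \ref{l:int} is a version of the expansions in \cite{cm}, and we prove it in the form we need.

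Section \ref{s:pr} contains the variational setting and the description of Palais--Smale sequences. In Section \ref{s:circle} we construct the map into the circle and the deformations. Section \ref{s:test} is devoted to the test functions, and Section \ref{s:proof} to the proof of the theorems. Two technical lemmas are proved in the appendix.

\section{Notation and preliminaries}\label{s:pr}

We fix a smooth conformal metric on $\Sigma$, with area element $dA$. Let $H=H^1_0(\Sigma;\R^3)$ if $\partial\Sigma\ne\emptyset$. If $\Sigma$ is closed, let $H=H^1(\Sigma;\R^3)/\R^3$, each class being represented by its element of zero average. The scalar product of $H$ is $\langle u,v\rangle=\int\nabla u\cdot\nabla v\,dA$, and $\|\cdot\|$ is its norm.

A {\em divisor} will be a finite sum of Dirac masses on $\Sigma$ with non-negative integer coefficients. Boundary points are allowed. On probability measures we use the distance of $C^1(\Sigma)^*$, denoted by $\dist$, which induces the weak topology. Homology is singular homology with real coefficients, unless stated otherwise.

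\subsection{The functional}

For smooth maps vanishing near $\partial\Sigma$ we set
$$
V(u,v,w)=-\frac12\int_\Sigma u\cdot(v_x\wedge w_y+w_x\wedge v_y)\,dx\,dy,\qquad V(u)=V(u,u,u).
$$
The integrand does not depend on the coordinate, and an integration by parts shows that $V$ is symmetric. Wente's inequality \cite{w1,brc1} states that
\begin{equation}\label{eq:wente}
|V(u,v,w)|\le C\|u\|\,\|v\|\,\|w\|
\end{equation}
for compactly supported maps in the plane. By a partition of unity and the Poincar\'e inequality it holds on $\Sigma$, so $V$ extends continuously to $H$. Weak solutions of \eqref{eq:H} are the zeros of
$$
F:H\to H^*,\qquad F(u)[\psi]=\langle u,\psi\rangle-2V(u,u,\psi).
$$
They are smooth in the interior and continuous up to the boundary, see \cite{w1,brc1}.

The inverse stereographic projection
$$\Pi(z)=\frac{(2x,\,2y,\,|z|^2-1)}{1+|z|^2}$$
solves the system in the plane. Moreover $|\nabla\Pi|^2dx\,dy=8\pi\omega$, where $\omega$ is the round area form of $\C\cup\{\infty\}$ with total mass one.

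Suppose $u$ is a solution with $|u-c|\equiv1$. From $\Delta|u-c|^2=0$ we get $|\nabla u|^2=-2(u-c)\cdot u_x\wedge u_y$. This is the equality case of $2|u_x\wedge u_y|\le|\nabla u|^2$, so $u=c+\Pi\circ f$ with $f:\Sigma\to\C\cup\{\infty\}$ holomorphic. Hence
\begin{equation}\label{eq:triv}
|\nabla u|^2dA=8\pi f^*\omega .
\end{equation}
If $\partial\Sigma\neq\emptyset$, then $f$ is constant on the boundary, hence constant, and $u=0$.

For $V(u)>0$ we define the scale invariant functional
$$
E(u)=\frac{\|u\|^6}{32\pi V(u)^2}.
$$
We consider it on $\mathcal S=\{\|u\|=1,\ V(u)>0\}$, and write
$$E^a=\{u\in\mathcal S: E(u)<a\},\qquad \mu_u=|\nabla u|^2dA\quad(u\in\mathcal S).$$
The functional $E$ is smooth on $\mathcal S$, and $\inf E>0$ by \eqref{eq:wente}. The sets $\{E\le a\}$ are complete. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:lip}
\dist(\mu_u,\mu_v)\le2\|u-v\|.
\end{equation}

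\subsection{Palais--Smale sequences}

We use the following consequence of the bubbling theorem of Brezis and Coron and of their classification of entire solutions.

\begin{thm}[\cite{brc2}]\label{th:brc}
Let $(h_n)$ be bounded in $H^1_0(\mathbb D;\R^3)$, where $\mathbb D$ is the unit disc, and suppose that $F(h_n)\to0$ in $H^{-1}$. Then, along a subsequence, $\|h_n\|^2$ converges to an integer multiple of $8\pi$.
\end{thm}

A localization argument, given in the appendix, extends this to $\Sigma$.

\begin{lem}\label{l:ps}
Let $(v_n)$ be bounded in $H$, with $F(v_n)\to0$ in $H^*$. Then there are a solution $v$ of \eqref{eq:H} and a divisor $D$ such that, along a subsequence,
$$|\nabla v_n|^2dA\rightharpoonup|\nabla v|^2dA+8\pi D .$$
\end{lem}

For an integer $j\ge1$ let $K_j$ be the set of probability measures
\begin{equation}\label{eq:K}
\frac1j\,(f^*\omega+D),\qquad \deg f+\deg D=j,
\end{equation}
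where $D$ is a divisor and $f:\Sigma\to\C\cup\{\infty\}$ is holomorphic. If $\partial\Sigma\ne\emptyset$ we allow only constant maps $f$. We will argue by contradiction, assuming for a suitable integer $k$ that
$$
\hbox{every solution of \eqref{eq:H} with }\|u\|^2<8\pi(k+1)\hbox{ is trivial.}\leqno{(T_k)}
$$

\begin{cor}\label{c:ps}
Assume $(T_k)$. If $u_n\in\mathcal S$, $E(u_n)\to c<k+1$ and $\nabla E(u_n)\to0$, then $c$ is a positive integer and $\dist(\mu_{u_n},K_c)\to0$ along a subsequence.
\end{cor}

\begin{pf}
Identifying $H$ with $H^*$, we have
$$\nabla E(u)=6E(u)\Big(u-\frac{V(u,u,\cdot)}{V(u)}\Big).$$
Hence $v_n=u_n/(2V(u_n))$ satisfies $F(v_n)\to0$ and $\|v_n\|^2=8\pi E(u_n)$. The solution $v$ given by Lemma \ref{l:ps} has $\|v\|^2\le8\pi c$, so it is trivial. We conclude by \eqref{eq:triv}.
\end{pf}

\section{Mapping almost critical points into the circle}\label{s:circle}

From now on we fix an annulus as in Theorem \ref{th:en}. After shrinking it if necessary, we identify it conformally with
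$$
A=(\R/L\Z)\times(-2,2),\qquad L=\max\{8,4/\mathfrak m\}.
$$
Since $H_1(\Sigma;\Z)$ is free, there is a continuous map $\varphi:\Sigma\to S^1\subset\C$ with degree $q\neq0$ on the core of $A$. If $\Sigma$ is closed we take $\varphi=\exp(2\pi i\int\alpha)$, where $\alpha$ is a real harmonic one-form with integer periods. For a divisor $D=\sum\delta_{z_i}$ we write $\varphi(D)=\prod\varphi(z_i)$.

The purpose of this section is to extend $\varphi$ from divisors to a neighborhood of $K_j$, and to push the sublevels of $E$ into that neighborhood.

\begin{pro}\label{p:theta}
The set $K_j$ is compact. There is a continuous map $\Theta_j:K_j\to S^1$ such that $\Theta_j(D/j)=\varphi(D)$ for every divisor $D$ of degree $j$.
\end{pro}

\begin{pf}
If $\partial\Sigma\neq\emptyset$, then $K_j$ is the $j$-th symmetric product of $\Sigma$ and the statement is clear.

Suppose $\Sigma$ is closed. By Abel's theorem \cite[\S20]{fo}, two divisors $D_0,D_1$ of degree $j$ are linearly equivalent if and only if $D_0-D_1$ bounds a chain on which all holomorphic one-forms have zero integral. This is a closed condition, namely equality in the Jacobian. It implies $\varphi(D_0)=\varphi(D_1)$, because $\alpha$ is the real part of a holomorphic form. In particular, the set $\mathcal P$ of triples $(D_0,D_1,s)$, with $D_0,D_1$ linearly equivalent of degree $j$ and $s\in[0,1]$, is compact.

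Let $\nu=dA/|\Sigma|$, and let $p_D$ be the solution with zero average of $\frac1{4\pi}\Delta p_D\,dA=D-j\nu$. The map $D\mapsto p_D$ is continuous with values in $L^1$. We set
$$
M(D_0,D_1,s)=j\nu+\frac1{4\pi}\Delta\log\big(se^{p_{D_0}}+(1-s)e^{p_{D_1}}\big)\,dA .
$$
The logarithm lies between $p_{D_0}$ and $p_{D_1}$, so it depends continuously in $L^1$ on the triple. Hence $M$ is continuous with values in distributions.

For $s=0$ and $s=1$ the value of $M$ is $D_1$ and $D_0$ respectively. For $0<s<1$ there is a meromorphic function $f$ whose zeros minus poles are $D_0-D_1$, normalized by $|f|^2=\frac s{1-s}e^{p_{D_0}-p_{D_1}}$. Denoting by $f^*(\infty)$ its divisor of poles, we have
$$\frac1{4\pi}\Delta\log(1+|f|^2)\,dA=f^*\omega-f^*(\infty),$$
and therefore
$$
M(D_0,D_1,s)=f^*\omega+D,\qquad D=D_1-f^*(\infty)\ge0 .
$$
Conversely, every measure in \eqref{eq:K} is a value of $M/j$. Take $D_0=D+f^*(0)$, $D_1=D+f^*(\infty)$ and a suitable $s$ if $f$ is non-constant, and take $D_0=D_1=D$ otherwise. Thus $M/j$ is a continuous surjection from $\mathcal P$ onto $K_j$. It follows that $K_j$ is compact and that $M/j$ is a quotient map.

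It remains to check that the continuous function $\varphi(D_1)$ is constant on the fibers of $M$. The measure $f^*\omega+D$ determines $D$, which is its atomic part, and hence $f^*\omega$. If $f^*\omega=g^*\omega\neq0$, then $g\circ f^{-1}$ is locally an orientation preserving isometry of the round sphere. By analytic continuation, $g$ is the composition of $f$ with a rotation. So $f^*(\infty)$ and $g^*(\infty)$ are linearly equivalent, and the measure determines $\varphi(D_1)$.
\end{pf}

By Tietze's theorem we extend $\Theta_j$ to a continuous complex valued function on all probability measures. We fix $r=r_j\in(0,1/j)$ such that
\begin{equation}\label{eq:r}
|\Theta_j(\mu)-\Theta_j(\mu')|<1\qquad\hbox{if }\mu'\in K_j\hbox{ and }\dist(\mu,\mu')<3r .
\end{equation}
Let $\mathcal N_j(\rho)=\{u\in\mathcal S:\dist(\mu_u,K_j)<\rho\}$. By \eqref{eq:r} we have a continuous map
$$
\Psi_j:\mathcal N_j(3r)\to\C\setminus\{0\},\qquad\Psi_j(u)=\Theta_j(\mu_u).
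$$

\begin{lem}\label{l:def}
Assume $(T_k)$. Then $E^1=\emptyset$. Moreover, for $1\le j\le k$ and all sufficiently small $\delta>0$ the following hold.
\begin{description}
\item[(i)] The inclusion $(E^{j+\delta},E^{j-\delta})\subset(E^{j+1},E^j)$ induces an isomorphism in homology.
\item[(ii)] There is a homotopy $\eta_t:E^{j+\delta}\to E^{j+\delta}$, $t\in[0,1]$, starting at the identity, which does not increase $E$, fixes the points of $\mathcal N_j(r)$, and satisfies
$$\eta_1(E^{j+\delta})\subset E^{j-\delta}\cup\mathcal N_j(3r).$$
\end{description}
\end{lem}

\begin{pf}
By Ekeland's principle there is a Palais--Smale sequence at the level $\inf E$. Corollary \ref{c:ps} then gives $\inf E\ge1$.

The same corollary shows that $\|\nabla E\|$ is bounded away from zero on $E^{-1}(I)$, for every compact interval $I\subset(0,k+1)$ containing no integer. Hence the negative gradient flow, suitably cut off, pushes every compact subset of $E^{j+1}$ into $E^{j+\delta}$. Likewise it pushes every compact subset of $E^j$ into $E^{j-\delta}$. So $H_*(E^{j+1},E^{j+\delta})=H_*(E^j,E^{j-\delta})=0$, which implies (i).

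Again by Corollary \ref{c:ps}, there is $b>0$ such that $\|\nabla E\|\ge b$ on $\{|E-j|\le\frac12\}\setminus\mathcal N_j(r)$. By \eqref{eq:lip} we can choose a locally Lipschitz function $\lambda:\mathcal S\to[0,1]$ which vanishes on $\mathcal N_j(r)\cup\{E\le j-\frac12\}$ and equals one on $\{E\ge j-\frac14\}\setminus\mathcal N_j(2r)$. Let $\delta<\min\{\frac14,\frac{br}4\}$, and let $\eta_t$ be the flow at time $2\delta t$ of the vector field
$$-\lambda\,\frac{\nabla E}{\|\nabla E\|^2},$$
whose norm on $E^{j+\delta}$ is at most $1/b$.

Suppose $u\in E^{j+\delta}$ and $E(\eta_1u)\ge j-\delta$. The trajectory must meet $\mathcal N_j(2r)$, since otherwise $E$ would decrease by $2\delta$. Its length is at most $2\delta/b<r/2$. By \eqref{eq:lip} it ends in $\mathcal N_j(3r)$.
\end{pf}

\section{Mapping barycenters into sublevels of $E$}\label{s:test}

We write the points of $A$ as $z=(x,y)$. Given $\tau\in(0,1)$ and integers $1\le j\le k$, we consider the non-empty convex set
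$$
\mathcal Y_j=\{\mathbf y\in[-\tau,\tau]^j:\ y_{i+1}-y_i\ge\tau/k\hbox{ for all }i<j\}.
$$
Removing one entry from an element of $\mathcal Y_j$ gives an element of $\mathcal Y_{j-1}$. To $\mathbf y\in\mathcal Y_j$ and $\zeta\in S^{2j-1}\subset\C^j$ we associate
$$
t_i=|\zeta_i|,\qquad z_i=\Big(\frac L{2\pi}\arg\zeta_i,\ y_i\Big),\qquad e(\zeta)=\Big(\sum_it_i^3\Big)^{-2}.
$$
The value of $\arg\zeta_i$ is irrelevant when $\zeta_i=0$. The map $\zeta\mapsto\sum t_i^2\delta_{z_i}$ identifies $S^{2j-1}$ with the barycenters having at most one point on each circle $\{y=y_i\}$. By H\"older's inequality $e(\zeta)\le j$, with equality only when all the $t_i$ are equal.

\begin{pro}\label{p:test}
There are $\tau\in(0,1)$, an integer $k\le CL$ with $C$ an absolute constant, and, for small $\e>0$, maps
$$\Phi^\e_{j,\mathbf y}:S^{2j-1}\to\mathcal S,\qquad 1\le j\le k,\quad\mathbf y\in\mathcal Y_j,$$
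which are jointly continuous in $(\mathbf y,\zeta)$ and have the following properties.
\begin{description}
\item[(a)] The restriction of $\Phi^\e_{j,\mathbf y}$ to $\{\zeta_i=0\}$ is $\Phi^\e_{j-1,\mathbf y'}$, where $\mathbf y'$ is obtained by removing $y_i$.
\item[(b)] As $\e\to0$, the function $u=\Phi^\e_{j,\mathbf y}(\zeta)$ satisfies $E(u)\to e(\zeta)$ and $\dist(\mu_u,\sum t_i^2\delta_{z_i})\to0$, uniformly in $(\mathbf y,\zeta)$.
\item[(c)] $E\circ\Phi^\e_{k,\mathbf y}<k$ on $S^{2k-1}$.
\end{description}
\end{pro}

We need two lemmas. Fix once and for all a smooth radial function $\chi:\R^2\to[0,1]$, equal to one for $|z|\le\frac12$ and supported in $\{|z|<1\}$. Let $e_1,e_2,e_3$ be the standard basis of $\R^3$, and set
$$
W_\e(z)=\chi(z)\big(\Pi(z/\e)-e_3\big)=\chi(z)\,\frac{(2\e x,\,2\e y,\,-2\e^2)}{\e^2+|z|^2}.
$$
A {\em bubble with center $z$ and rotation $R\in SO(3)$} is the map $R\,W_\e(\cdot-z)$, where $z\in A$ has $|y|<1$. It is supported in $A$, and we extend it by zero to $\Sigma$.

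Given two centers $z\ne z'$ with rotations $R,R'$, we define
\begin{equation}\label{eq:kappa}
\kappa=\chi(z-z')\,\frac{v^\perp\cdot Qv^\perp-v\cdot Qv}{|z-z'|^2},\qquad Q=R^TR',\quad v=\frac{z-z'}{|z-z'|}.
\end{equation}
Here $(x,y)^\perp=(-y,x)$, the plane is regarded as $\R^2\times\{0\}\subset\R^3$, and differences are taken in the flat cylinder. We set $\kappa=0$ if $|z-z'|\ge1$. The next lemma is proved in the appendix.

\begin{lem}\label{l:int}
Let $d>0$, and let $w,w',w''$ be bubbles whose centers have mutual distances at least $d$. Then
\begin{gather}
\big|\|w\|^2-8\pi\big|+|F(w)[w]|+|F(w)[w']|\le C\e^2,\label{eq:i1}\\
\big|\langle w,w'\rangle-8\pi\kappa\,\e^2\big|\le C\e^2+o(\e^2),\label{eq:i2}\\
V(w,w',w'')=o(\e^2),\qquad\int|\nabla w||\nabla w'|\,dA=o(1).\label{eq:i3}
\end{gather}
The constant $C$ is absolute. For fixed $d$, the remainders are uniform in the centers and the rotations. If $|z-z'|\ge2$, then $\langle w,w'\rangle=F(w)[w']=0$.
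\end{lem}

We now prescribe the rotation as a function of the center. For $a\in\R^3$ let $J_a$ be the matrix of $v\mapsto a\wedge v$. Given $N\ge2$ with $NL\in2\pi\Z$, we define the {\em rolling field}
$$
R(x,y)=\exp(NxJ_{e_2})\exp(-NyJ_{e_1}),
$$
which is a smooth map from $A$ to $SO(3)$. Let $\kappa(z,z')$ be the quantity \eqref{eq:kappa} with rotations $R(z)$ and $R(z')$. Let also
$$
\kappa_0(\xi)=\chi(\xi,0)\,\frac{1-\cos N\xi}{\xi^2},\qquad\kappa_0(0)=\frac{N^2}2 .
$$
We have $\kappa_0\ge0$ everywhere, and $\kappa_0(\xi)\ge N^2/3$ for $|\xi|\le1/N$.

\begin{lem}\label{l:roll}
There is $\tau\in(0,1)$, depending on $N$ and $L$, such that
$$\kappa(z,z')\ge\kappa_0(x-x')-1\qquad\hbox{whenever }z\neq z'\hbox{ and }|y|,|y'|\le\tau.$$
\end{lem}

\begin{pf}
By compactness it suffices to show that $\kappa(z,z')\to\kappa_0(x_0-x_0')$ when $z\to(x_0,0)$, $z'\to(x_0',0)$ and $z\ne z'$.

If $x_0\ne x_0'$, then in the limit $v=\pm e_1$, $v^\perp=\pm e_2$, and $Q$ is the rotation about $e_2$ of angle $N(x_0'-x_0)$. The claim follows.

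Suppose $x_0=x_0'$. On $\{y=0\}$ we have $R^{-1}dR=N(J_{e_2}dx-J_{e_1}dy)$. Hence $Q=\exp J_a$ with
$$a=N(z'-z)^\perp+o(|z-z'|).$$
Every unit vector $v$ satisfies $v\cdot Qv=1-\frac12\big(|a|^2-(a\cdot v)^2\big)+O(|a|^4)$. Therefore
$$
v^\perp\cdot Qv^\perp-v\cdot Qv=\tfrac12\big((a\cdot v^\perp)^2-(a\cdot v)^2\big)+O(|a|^4)=\Big(\frac{N^2}2+o(1)\Big)|z-z'|^2,
$$
whatever the direction of $z-z'$.
\end{pf}

\begin{pf}[Proof of Proposition \ref{p:test}]
The numbers $N$ and $k$ will be chosen below, and $\tau$ is given by Lemma \ref{l:roll}. We set
$$
w_i=R(z_i)W_\e(\cdot-z_i),\qquad u=\sum_{i=1}^jt_iw_i,\qquad\Phi^\e_{j,\mathbf y}(\zeta)=\frac u{\|u\|}.
$$
Continuity and (a) are clear. The centers are at mutual distance at least $d=\tau/k$, so Lemma \ref{l:int} applies. Put
$$a_{il}=\langle w_i,w_l\rangle-8\pi\delta_{il},\qquad b_{il}=F(w_i)[w_l].$$
For fixed $N,k,\tau$ these numbers are $O(\e^2)$. By the symmetry of $V$ and \eqref{eq:i3},
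\begin{align*}
\|u\|^2&=8\pi+\sum_{i,l}t_it_la_{il},\\
2V(u)&=\sum_it_i^3(8\pi+a_{ii}-b_{ii})+3\sum_{i\ne l}t_i^2t_l(a_{il}-b_{il})+o(\e^2).
\end{align*}
In particular $V(u)>0$ for small $\e$. Since $E(u)=\|u\|^6/\big(8\pi(2V(u))^2\big)$, we obtain
\begin{equation}\label{eq:G}
\log\frac{E(u)}{e(\zeta)}=G(t)+o(\e^2),
\end{equation}
where
$$
8\pi G(t)=3\sum_{i,l}t_it_la_{il}-\frac2{\sum_it_i^3}\Big(\sum_it_i^3(a_{ii}-b_{ii})+3\sum_{i\neq l}t_i^2t_l(a_{il}-b_{il})\Big).
$$
This proves the first part of (b). The second follows from \eqref{eq:i3} and from $|\nabla w_i|^2dA\rightharpoonup8\pi\delta_{z_i}$.

To prove (c) we take $j=k$ and consider first the equal weights $\bar t=(k^{-1/2},\dots,k^{-1/2})$. For these,
$$
8\pi k\,G(\bar t)=-3\sum_{i\ne l}a_{il}+\sum_i(a_{ii}+2b_{ii})+6\sum_{i\neq l}b_{il}.
$$
Let $P$ be the number of ordered pairs $(i,l)$, including those with $i=l$, such that $|x_i-x_l|<2$. Let $P_0$ be the number of ordered pairs with $i\ne l$ and $|x_i-x_l|\le1/N$. Pairs not counted by $P$ do not contribute to $G$. By Lemmas \ref{l:int} and \ref{l:roll},
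\begin{equation}\label{eq:Gbar}
k\,G(\bar t)\le\e^2\big(-N^2P_0+C_1P\big)+o(\e^2),
\end{equation}
with an absolute constant $C_1>0$.

We now fix $N\in[22C_1+2,\,22C_1+3]$ with $NL\in2\pi\Z$, which is possible since $L\ge8$. We set
$$m=\lceil NL\rceil,\qquad k=2m,$$
so that $k\le CL$. Divide $\R/L\Z$ into $m$ equal half-open arcs. Their length lies between $\frac1{2N}$ and $\frac1N$. Let $n_p$ be the number of indices $i$ with $x_i$ in the $p$-th arc, and let $T=\sum_pn_p^2$. By the Cauchy--Schwarz inequality $T\ge k^2/m=2k$, and hence
$$P_0\ge T-k\ge T/2 .$$
Each arc is at distance less than $2$ from at most $8N+3\le11N$ arcs. Using $2n_pn_{p'}\le n_p^2+n_{p'}^2$ we get $P\le11NT$. Thus
$$
-N^2P_0+C_1P\le-\tfrac12N(N-22C_1)\,T\le-2k ,
$$
and \eqref{eq:Gbar} gives $G(\bar t)\le-\e^2$ for small $\e$, for every position of the centers.

As a function of $t$, $G$ has Lipschitz constant $O(\e^2)$, uniformly in the centers. So $G\le-\e^2/2$ in a neighborhood of $\bar t$ which depends neither on $\e$ nor on the centers. There \eqref{eq:G} gives $E(u)<e(\zeta)\le k$. Outside this neighborhood $e(\zeta)$ is bounded away from $k$, and (c) follows from (b).
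\end{pf}

\section{Proof of Theorems \ref{th:ex} and \ref{th:en}}\label{s:proof}

We first recall a form of the cap product. Suppose a space $X$ is the union of two open sets $Y$ and $U$, and let $o\in H^1(U)$. By excision $H_*(X,Y)\cong H_*(U,U\cap Y)$, so $o$ defines a homomorphism
$$o\cap{}:H_p(X,Y)\to H_{p-1}(X,Y).$$
This is natural with respect to maps of triads $(X;Y,U)$.

We give odd dimensional spheres their complex orientation. In $S=S^{2j-1}$ we consider
$$
S_i=\{\zeta_i=0\}\cong S^{2j-3},\qquad Z=S_1\cup\dots\cup S_j .
$$
Let $\theta_i\in H^1(S\setminus Z)$ be the pull-back of the standard generator of $H^1(\C\setminus\{0\})$ by $\zeta_i$.

\begin{lem}\label{l:cap}
Let $j\ge2$, and let $O\subset S$ be an open set containing $Z$. Then, for the triad $(S;O,S\setminus Z)$,
$$
\partial\big((\theta_1+\dots+\theta_j)\cap[S]\big)=\pm\big([S_1]+\dots+[S_j]\big)\qquad\hbox{in }H_{2j-3}(O).
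$$
\end{lem}

\begin{pf}
By naturality we may shrink $O$, and so assume that it is invariant under permutations of the coordinates. The set $B_i=\{\zeta\in S:\zeta_i\in[0,\infty)\}$ is a closed disc of dimension $2j-2$ with boundary $S_i$, and $B_i\setminus Z$ is a regular level set of $\arg\zeta_i$. By Poincar\'e duality in $S\setminus Z$ we have $\theta_i\cap[S]=\pm[B_i]$ in $H_{2j-2}(S,O)$. Hence $\partial(\theta_i\cap[S])=\pm[S_i]$.

The sign does not depend on $i$. Indeed, a permutation of the coordinates is complex linear, so it preserves the orientation of $S$ and respects those of the spheres $S_i$. It also permutes the classes $\theta_i$ accordingly.
\end{pf}

Let $k$ and $\tau$ be as in Proposition \ref{p:test}, and assume $(T_k)$. For each $j\le k$, with $r=r_j$ as in \eqref{eq:r}, we set
$$
O_j=\Big\{\zeta\in S^{2j-1}:\ \sum_i\Big||\zeta_i|^2-\frac1j\Big|<\frac r2\Big\}.
$$
This set does not meet $Z$, because $r<1/j$. We choose $\delta=\delta_j$ so small that Lemma \ref{l:def} applies and that $e\le j-2\delta$ outside $O_j$. Finally, by Proposition \ref{p:test}, we fix $\e$ so small that (c) holds and that, for all $j\le k$ and $\mathbf y\in\mathcal Y_j$, the map $\Phi=\Phi^\e_{j,\mathbf y}$ satisfies
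\begin{gather}
\Phi(S^{2j-1})\subset E^{j+\delta},\qquad\Phi(S^{2j-1}\setminus O_j)\subset E^{j-\delta},\label{eq:c1}\\
\dist\Big(\mu_{\Phi(\zeta)},\frac1j\sum_i\delta_{z_i}\Big)<r\qquad\hbox{for }\zeta\in O_j.\label{eq:c2}
\end{gather}
We define
$$
\beta_j=(\Phi^\e_{j,\mathbf y})_*[S^{2j-1}]\in H_{2j-1}(E^{j+1},E^j).
$$
Since $\mathcal Y_j$ is convex, this class does not depend on $\mathbf y$.

\begin{pro}\label{p:ind}
Under the assumption $(T_k)$, we have $\beta_j\ne0$ for $j=1,\dots,k$.
\end{pro}

\begin{pf}
We argue by induction. Fix $j$ and $\mathbf y$, write $S=S^{2j-1}$ and $\Phi=\Phi^\e_{j,\mathbf y}$, and set
$$
Y=E^{j-\delta},\qquad U=\mathcal N_j(3r)\cap E^{j+\delta},\qquad X=Y\cup U,\qquad O=\Phi^{-1}(Y).
$$
By \eqref{eq:c1} and \eqref{eq:c2} we have $Z\subset O$ and $\Phi(O_j)\subset\mathcal N_j(r)$, and $\Phi$ is a map of triads
$$\Phi:(S;O,O_j)\to(X;Y,U).$$
Let $o\in H^1(U)$ be the pull-back by $\Psi_j$ of the generator of $H^1(\C\setminus\{0\})$. By \eqref{eq:r}, \eqref{eq:c2} and Proposition \ref{p:theta},
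$$\Big|\Psi_j\circ\Phi-\prod_i\varphi(z_i)\Big|<1\qquad\hbox{on }O_j.$$
These two maps are therefore homotopic in $\C\setminus\{0\}$. Since $\varphi$ has degree $q$ on each circle $\{y=y_i\}$, it follows that
\begin{equation}\label{eq:o}
\Phi^*o=q\,(\theta_1+\dots+\theta_j)\qquad\hbox{in }H^1(O_j).
\end{equation}

Suppose that $\beta_j=0$. By Lemma \ref{l:def}(i), the class $\Phi_*[S]$ vanishes in $H_{2j-1}(E^{j+\delta},Y)$. The map $\eta_1$ of Lemma \ref{l:def}(ii) sends $(E^{j+\delta},Y)$ into $(X,Y)$, so $(\eta_1\circ\Phi)_*[S]=0$ in $H_{2j-1}(X,Y)$. The homotopy $\eta_t\circ\Phi$ takes values in $X$, since the points of $\Phi(O_j)$ do not move and the others remain in $Y$. Consequently
\begin{equation}\label{eq:zero}
\Phi_*[S]=0\qquad\hbox{in }H_{2j-1}(X,Y).
\end{equation}

If $j=1$, then $Y=\emptyset$, $X=U$ and $O_1=S^1$. By \eqref{eq:o} the class $o$ takes the value $q\ne0$ on $\Phi_*[S]$, contradicting \eqref{eq:zero}.

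If $j\ge2$, we take the cap product of \eqref{eq:zero} with $o$ and apply the boundary operator. By naturality, \eqref{eq:o} and Lemma \ref{l:cap},
$$
0=\partial\big(o\cap\Phi_*[S]\big)=\pm q\sum_{i=1}^j\Phi_*[S_i]\qquad\hbox{in }H_{2j-3}(Y).
$$
We map this identity to $H_{2j-3}(E^j,E^{j-1})$. By Proposition \ref{p:test}(a), each term $\Phi_*[S_i]$ becomes $\beta_{j-1}$. So $qj\,\beta_{j-1}=0$. Since the coefficients are real, this contradicts the inductive hypothesis.
\end{pf}

\begin{pf}[Proof of Theorem \ref{th:en}]
By Proposition \ref{p:test}(c), the image of $\Phi^\e_{k,\mathbf y}$ lies in $E^k$, so $\beta_k=0$. This contradicts Proposition \ref{p:ind}, and $(T_k)$ must be false. Hence there is a non-trivial solution with $\|u\|^2<8\pi(k+1)$. The estimate follows because $k\le CL$ and $L=\max\{8,4/\mathfrak m\}$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{th:ex}]
If $\Sigma$ is simply connected, it is conformally a disc or a sphere, and all solutions are trivial by \cite{w2} and \cite[Lemma A.1]{brc2}. Otherwise its interior contains a smooth simple closed curve which is non-zero in $H_1(\Sigma;\Z)$. A tubular neighborhood of this curve is an annulus to which Theorem \ref{th:en} applies.
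\end{pf}

\section{Appendix}

\begin{pf}[Proof of Lemma \ref{l:ps}]
Along a subsequence, $v_n\to v$ weakly in $H$ and strongly in $L^2$. Put $h_n=v_n-v$. If $\phi$ is smooth and vanishes near $\partial\Sigma$, the symmetry of $V$ gives
$$|V(\phi,h_n,\psi)|\le C_\phi\|h_n\|_{L^2}\|\psi\|.$$
By density and \eqref{eq:wente} it follows that $V(\phi,h_n,\cdot)\to0$ in $H^*$ for every $\phi\in H$. In particular $F(h_n)[\phi]\to0$ for each fixed $\phi$. From
$$F(v_n)=F(v)+F(h_n)-4V(v,h_n,\cdot)$$
we deduce first that $F(v)=0$, and then that $F(h_n)\to0$ in $H^*$.

We may assume that $|\nabla h_n|^2dA\rightharpoonup\nu$. Then $|\nabla v_n|^2dA\rightharpoonup|\nabla v|^2dA+\nu$, and we have to show that $\nu/8\pi$ is a divisor.

Let $\rho\ge0$ be a smooth function on $\Sigma$. Since $h\cdot(h\wedge a)=0$ for every vector $a$, we have $V(h,h,\rho^3h)=V(\rho h)$ for smooth $h$, and by density for $h\in H$. Testing $F(h_n)$ on $\rho^3h_n$ and using \eqref{eq:wente}, we obtain
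$$\int\rho^3\,d\nu\le C\Big(\int\rho^2\,d\nu\Big)^{3/2}.$$
Hence $\nu(B)\le C\nu(B)^{3/2}$ for every closed set $B$. So $\nu(B)$ is either zero or at least $C^{-2}$, and $\nu$ is a finite sum of atoms.

Let $p$ be one of the atoms. Let $\Omega$ be a coordinate disc centered at $p$, or a half-disc if $p\in\partial\Sigma$, whose closure contains no other atom. Choose cutoff functions $\rho_1,\rho_2,\rho_3$ which equal one near $p$ and vanish outside $\overline\Omega$ and near $\partial\Omega\setminus\partial\Sigma$, with $\rho_{i+1}=1$ near the support of $\rho_i$. Then $(\rho_3-\rho_1)h_n\to0$ strongly in $H$. By the locality of $F$ and \eqref{eq:wente}, uniformly for $\psi$ in the unit ball of $H^1_0(\Omega;\R^3)$,
$$
F(\rho_1h_n)[\psi]=F(\rho_1h_n)[\rho_2\psi]=F(\rho_3h_n)[\rho_2\psi]+o(1)=F(h_n)[\rho_2\psi]+o(1)=o(1).
$$
The domain $\Omega$ is conformally a disc, and both $F$ and the norm are conformally invariant. Theorem \ref{th:brc} therefore applies to $\rho_1h_n\in H^1_0(\Omega;\R^3)$. It gives $\nu(\{p\})=\lim\|\rho_1h_n\|^2\in8\pi\Z$.
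\end{pf}

\begin{pf}[Proof of Lemma \ref{l:int}]
The last assertion holds because the supports are disjoint. From the explicit formula for $W_\e$ we have
\begin{equation}\label{eq:W}
\|W_\e\|_{L^1}\le C\e,\qquad\|\nabla W_\e\|_{L^1}\le C\e|\log\e|,\qquad\|W_\e\|_{C^2(|z|\ge\rho)}\le C_\rho\,\e .
\end{equation}
Since $W_\e=\Pi(\cdot/\e)-e_3$ for $|z|\le\frac12$, we find $\|W_\e\|^2=8\pi+O(\e^2)$. For the same reason the error $-\Delta W_\e+2(W_\e)_x\wedge(W_\e)_y$ vanishes for $|z|\le\frac12$, and it is bounded by $C\e$ elsewhere. The system is invariant under $SO(3)$, so $|F(w)[\psi]|\le C\e\|\psi\|_{L^1}$ for $\psi$ supported in $A$. This proves \eqref{eq:i1}.

Every point of $A$ is at distance less than $d/2$ from at most one of the three centers. So \eqref{eq:W} gives
$$
\int|w||\nabla w'||\nabla w''|\le C_d\,\e^3|\log\e|,\qquad\int|\nabla w||\nabla w'|\le C_d\,\e^2|\log\e|,
$$
which proves \eqref{eq:i3}.

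We turn to \eqref{eq:i2}. As $\e\to0$,
$$
\e^{-1}W_\e\to\Gamma:=2\chi(z)\,\frac{(x,y,0)}{|z|^2}=2\chi\,(\nabla\log|z|,0),
$$
in $L^1$ and smoothly away from the origin. In the sense of distributions,
$$-\Delta\Gamma=-4\pi(\partial_x\delta_0,\partial_y\delta_0,0)+g,$$
where $g$ is a fixed smooth map with compact support.

Let $\vartheta$ be a cutoff function equal to one in $B_{d/4}(z)$ and supported in $B_{d/2}(z)$. We write
$$
\langle w,w'\rangle=\int w\cdot\big(-\Delta(\vartheta w')\big)+\int(1-\vartheta)(-\Delta w)\cdot w' .
$$
After division by $\e^2$, each integrand is the product of a factor converging in $L^1$ and a factor converging uniformly. Therefore
$$
\e^{-2}\langle w,w'\rangle\to4\pi\sum_{a,b=1}^2Q_{ab}\,\partial_a\Gamma^b(z-z')+\int g(\cdot-z)\cdot Q\,\Gamma(\cdot-z'),
$$
uniformly in the centers and the rotations. The last integral is bounded by $\|g\|_{L^\infty}\|\Gamma\|_{L^1}$. With $v$ as in \eqref{eq:kappa},
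$$
\partial_a\Gamma^b(z-z')=2\chi(z-z')\,\frac{\delta_{ab}-2v_av_b}{|z-z'|^2}+O(1),
$$
where the remainder comes from $\nabla\chi$ and is bounded by an absolute constant. Finally,
$$\sum_{a,b=1}^2Q_{ab}(\delta_{ab}-2v_av_b)=v^\perp\cdot Qv^\perp-v\cdot Qv ,$$
and \eqref{eq:i2} follows.
\end{pf}

\end{document}
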